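\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[The flatness conjecture and low dimensional rectifiable sets]{The David--Mayboroda flatness conjecture and low dimensional rectifiable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\R^n$ be Ahlfors regular of dimension $d<n-1$, and let $D_\beta$ be the smooth distance to $\Gamma$. When $\Gamma$ is uniformly rectifiable, the Green function of $-\diver D_\beta^{d+1-n}\nabla$ is known to be close to a multiple of $D_\beta$ at most scales and locations. The converse fails for the ``magic'' exponent $\beta=n-d-2$, for which $D_\beta$ is the Green function of every Ahlfors regular set.

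David and Mayboroda conjectured that for any other exponent, $D_\beta$ is a solution only when $\Gamma$ is a plane equipped with a flat measure. We prove this conjecture in all dimensions, with no smallness or rectifiability assumption.

As a consequence, for each non-magic exponent, the Green function estimates of David, Feneuil, and Mayboroda characterize uniform rectifiability, and so does Feneuil's sufficient condition for the $A_\infty$ property of the harmonic measure.
\end{abstract}

\maketitle

\noindent{\bf Key words.} Uniform rectifiability, Green function, smooth distance, free boundary problems, low dimensional boundaries, degenerate elliptic operators.

\tableofcontents

\section{Introduction}

\subsection{History and Motivation}

Consider a well connected domain of $\R^n$ whose boundary is Ahlfors regular of dimension $n-1$. Its harmonic measure is $A_\infty$ with respect to the surface measure exactly when the boundary is uniformly rectifiable (see \cite{HM,HMU}, and \cite{AHMMT} for the role of connectivity). No such statement can hold for sets of dimension $d\le n-2$, which are polar for the Laplacian.

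To reach those sets, David, Feneuil, and Mayboroda \cite{DFM1,DFM2} replaced the Laplacian by the operator $-\diver D_\beta^{d+1-n}\nabla$, where $D_\beta$ is a smooth substitute for the distance to the boundary. David and Mayboroda \cite{DM1} and Feneuil \cite{Fen} proved that the corresponding harmonic measure is $A_\infty$ on every uniformly rectifiable set of dimension $d<n-1$. On these sets the Green function behaves like $D_\beta$. A weak form of this fact is in \cite{DM2}, and a Carleson measure estimate is in \cite{DFM3}.

The purpose of this theory was a criterion of uniform rectifiability, so one needs converses. Here David, Engelstein, and Mayboroda \cite{DEM} found an obstruction. If $\beta=n-d-2$, then
\begin{equation}\label{eq}
\diver\big(D_\beta^{d+1-n}\nabla D_\beta\big)=0
\end{equation}
outside of \emph{any} Ahlfors regular set. So $D_\beta$ is itself the Green function with pole at infinity, and the above estimates hold whatever the geometry. David and Mayboroda \cite{DM2} proposed that this magic exponent is the only exception, in the sense that for other exponents \eqref{eq} should force the set and its measure to be flat. They named this property $\Upsilon_{\rm flat}$, and their converse theorem for low dimensional sets is conditional on it. For the same reason the converse was left open in \cite{DFM3}. Perstneva \cite{Pe}, who presents the conjecture as the main obstacle to the free boundary direction of the theory, obtained partial results near flat measures.

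Some unconditional criteria are known in all codimensions, but they involve other quantities: the proximity of the Green function to the distance to a \emph{plane} \cite{DM2}, the oscillations of $|\nabla D_\beta|$ \cite{DEM}, or the oscillations of the length of the gradient of the Green function \cite{FL}. They hold for the magic exponent too, and do not go through \eqref{eq}. The comparison with $D_\beta$ is known to characterize uniform rectifiability in codimension one \cite{DM2,FLM}.

In this article we prove the conjecture and deduce the missing converses for the Green function.

\subsection{Main results}

Let $n\ge2$ and $0<d<n$. We do not assume that $d$ is an integer. A nonzero Radon measure $\sigma$ on $\R^n$, with support $\Gamma$, is $d$-Ahlfors regular if
\begin{equation}\label{AR}
C_\sigma^{-1}r^d\le\sigma(B(x,r))\le C_\sigma r^d\qquad\text{for }x\in\Gamma,\ r>0.
\end{equation}
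Balls are open. We set $\Omega:=\R^n\setminus\Gamma$ and $\delta:=\dist(\cdot,\Gamma)$. The measure is {\bf flat} if $d$ is an integer and $\sigma$ is a constant multiple of the Lebesgue measure of an affine $d$-plane. For $\beta>0$ and $\gamma\in(-1,1)$, define on $\Omega$
\[
D_\beta(X):=\Big(\int_\Gamma|X-y|^{-d-\beta}d\sigma(y)\Big)^{-1/\beta},
\qquad L_{\beta,\gamma}:=-\diver D_\beta^{d+1+\gamma-n}\nabla ,
\]
and put $D_\beta=0$ on $\Gamma$. For every $\gamma$, the equation $L_{\beta,\gamma}D_\beta^{1-\gamma}=0$ is the same as \eqref{eq}. It holds for flat measures, since $D_\beta$ is then a multiple of $\delta$.

\begin{theorem}\label{Main1}
Let $0<d<n$ and $\beta>0$, with $\beta\ne n-d-2$. Let $\sigma$ be a $d$-Ahlfors regular measure such that \eqref{eq} holds in $\Omega$. Then $d$ is an integer and $\sigma$ is flat.
\end{theorem}

For the consequences we use the notation of \cite{Fen}. We write $f\in CM$ if $f\in L^\infty(\Omega)$ and there is $C$ such that
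\[
\int_{B(x,r)}|f|^2\,\delta^{d-n}\,dX\le Cr^d\qquad\text{for }x\in\Gamma,\ r>0 .
\]
A subset of $\Omega$ is a Carleson set if its indicator function is in $CM$. For $X\in\Omega$, we set $B_X:=B(X,\delta(X)/2)$. When $d<n-1$, we denote by $G$ the Green function of $L_{\beta,\gamma}$ with pole at infinity. It is a positive solution of $L_{\beta,\gamma}G=0$ in $\Omega$ that vanishes on $\Gamma$ (see \cite{DEM,DFM3}).

\begin{theorem}\label{Main2}
Let $\sigma$ be $d$-Ahlfors regular with $0<d<n-1$. Fix $\gamma\in(-1,1)$ and $\beta>0$, with $\beta\neq n-d-2$. The following are equivalent.
\begin{enumerate}[(i)]
\item $d$ is an integer and $\Gamma$ is uniformly rectifiable.
\item $D_\beta\nabla\ln\big(G/D_\beta^{1-\gamma}\big)\in CM$.
\item For each $\eta>0$, $\big\{X\in\Omega:\ \osc_{B_X}\ln\big(G/D_\beta^{1-\gamma}\big)>\eta\big\}$ is a Carleson set.
\item There are a function $b$, bounded from above and below by positive constants, and a vector field $\mathcal V$, such that $D_\beta\nabla b\in CM$, $\mathcal V\in CM$, and
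\[
\diver\big[(b\nabla D_\beta+\mathcal V)D_\beta^{d+1-n}\big]=0\qquad\text{weakly in }\Omega.
\]
\end{enumerate}
If $d<n-2$, they are also equivalent to
\begin{enumerate}[(i)]\setcounter{enumi}{4}
\item $D_\beta\nabla\big(D_{n-d-2}/D_\beta\big)\in CM$.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is the main theorem of \cite{DFM3}. The implications (i)$\Rightarrow$(iv) and (i)$\Rightarrow$(v) are the geometric lemmas of \cite[Subsection 1.3]{Fen}, where the $A_\infty$ property is deduced from (iv). What is new is that each condition implies (i). The restriction on $\beta$ is sharp, because (ii)--(v) hold for every $\sigma$ when $\beta=n-d-2$. We make no claim that the $A_\infty$ property alone implies (i).

There is also a qualitative statement.

\begin{theorem}\label{Main3}
Let $\sigma,d,\beta,\gamma$ be as in Theorem \ref{Main2}, and let $u$ be a positive solution of $L_{\beta,\gamma}u=0$ in $\Omega$. Let $\Gamma'\subset\Gamma$ be a Borel set with $\sigma(\Gamma')>0$. Assume that for each $x\in\Gamma'$, the quotient $u/D_\beta^{1-\gamma}$ has a positive and finite limit at $x$ in every cone $\{X:|X-x|\le K\delta(X)\}$ with $K$ large. Then $d$ is an integer and $\Gamma'$ is $d$-rectifiable.
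\end{theorem}

\subsection{Steps of the proof of Theorem \ref{Main1}}

We fix $n$, $d$, $\beta\ne n-d-2$, and $C_\sigma$. Unless stated otherwise, the constants in $\lesssim$ and $\eqsim$ depend only on them. We write
\[
D:=D_\beta,\quad k:=n-d,\quad s:=d+\beta,\quad \jb y:=(1+|y|^2)^{1/2},\quad \Phi(r):=\int_1^r\tau^{1-k}d\tau .
\]
Thus $\beta+2-k\ne0$, and \eqref{eq} says that $\Phi(D)$ is harmonic. The function $D$ is real analytic in $\Omega$, and a decomposition into dyadic annuli gives $D\eqsim\delta$ and $|\nabla D|\lesssim1$.

Let $\cG$ be the class of measures that satisfy \eqref{AR} and \eqref{eq}. It is invariant under rotations and under $\sigma\mapsto\sigma_{x,r}:=r^{-d}\sigma(x+r\,\cdot)$, which replaces $D$ by $r^{-1}D(x+r\,\cdot)$. The weak limits of $\sigma_{x,r_j}$, for $x\in\Gamma$, are called {\bf tangent measures} at $x$ if $r_j\to0$, and {\bf blow-downs} if $r_j\to\infty$.

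We use the following standard compactness property without further mention. If the measures $\sigma_j$ satisfy \eqref{AR} and $0\in\Gamma_j$, then a subsequence converges weakly to a measure $\sigma$ that satisfies \eqref{AR}. Along it, $\delta_j\to\delta$ and $D_j\to D$ locally uniformly in $\R^n$, and $D_j\to D$ in $C^\infty_{loc}(\Omega)$. In particular $\sigma\in\cG$ if all the $\sigma_j$ are in $\cG$.

The proof has four steps. The first one treats sets that are already contained in a hyperplane.

\begin{lemma}\label{StepA}
If $\sigma\in\cG$ and $\Gamma$ is contained in a hyperplane, then $\sigma$ is flat.
\end{lemma}

Its proof starts by rewriting \eqref{eq} as a first order identity involving a barycenter of $\sigma$. This identity gives a monotonicity formula at the points where a ball touches $\Gamma$. Above a hyperplane that contains $\Gamma$, it becomes the eikonal equation of the hyperbolic space.

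Next we linearize \eqref{eq} at touching points, and find that $\Gamma$ is a minimal surface in a viscosity sense (compare with \cite{AS,Wh}). We record this as follows.

\begin{lemma}\label{StepB}
If $\sigma\in\cG$, then $\Phi(\delta)$ is superharmonic in $\Omega$.
\end{lemma}

By the strong maximum principle, $\Gamma$ is then almost flat wherever $D/\delta$ is almost maximal. This could happen at very small scales only. A deformation and a linking argument carry the information to all larger scales.

\begin{lemma}\label{StepC}
Let $\sigma\in\cG$ satisfy $\sup_\Omega D/\delta=1$. Then every blow-down of $\sigma$ is flat, and its smooth distance equals the distance to its support.
\end{lemma}

The last step is a theorem of Bernstein type. It is proved by an improvement of flatness with touching paraboloids, in the spirit of Savin \cite{Sa}.

\begin{lemma}\label{StepD}
Let $\sigma\in\cG$ satisfy $\sup_\Omega D/\delta=1$. Then $\Gamma$ is contained in a hyperplane.
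\end{lemma}

Theorem \ref{Main1} follows from Lemmas \ref{StepD} and \ref{StepA}. Indeed, multiplying $\sigma$ by a constant preserves \eqref{eq}, so we may normalize $\sup D/\delta$ first and fix $C_\sigma$ afterwards. The four lemmas are proved in Sections \ref{SA}--\ref{SD}. Theorems \ref{Main2} and \ref{Main3} are deduced in Section \ref{SE}, by a compactness argument of the kind used in \cite{DEM,DM2}.

\section{Proof of Lemma \ref{StepA}}\label{SA}

For $X\in\Omega$, set
\[
R(X):=D(X)^{-\beta}=\int|X-y|^{-s}d\sigma(y),\qquad S(X):=\int|X-y|^{-s-2}d\sigma(y),
\]
so that $S\eqsim\delta^{-\beta-2}$, and define
\[
c(X):=\frac1{S(X)}\int y\,|X-y|^{-s-2}d\sigma(y),\qquad \rho(X):=|X-c(X)|.
\]

\begin{lemma}\label{Lbary}
Let $\sigma\in\cG$ and $X\in\Omega$. Then $\rho(X)\eqsim\delta(X)$,
\begin{equation}\label{grad}
\nabla\ln D(X)=\frac{X-c(X)}{\rho(X)^2},
\end{equation}
and
\begin{equation}\label{ball}
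D(Y)<D(X)\qquad\text{for }Y\in B(c(X),\rho(X)).
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla R=-sS\,(X-c)$ and $\Delta R=s(\beta+2-k)S$. With $p:=(k-2)/\beta$, we also have $D^{1-k}\nabla D=-\beta^{-1}R^{p-1}\nabla R$. Hence
\[
\diver(D^{1-k}\nabla D)=\frac{\beta+2-k}{\beta^2}\,R^{p-2}\big(|\nabla R|^2-s\beta RS\big).
\]
As $\beta+2-k\ne0$, the equation \eqref{eq} means that $sS\rho^2=\beta R$. This gives $\rho\eqsim\delta$, and also \eqref{grad}, because $\nabla\ln D=-\nabla R/(\beta R)$.

By the convexity of $a\mapsto a^{-s/2}$,
\[
|Y-y|^{-s}\ge|X-y|^{-s}+\frac s2|X-y|^{-s-2}\big(|X-y|^2-|Y-y|^2\big).
\]
The last factor is an affine function of $y$. So an integration against $\sigma$ yields
\[
R(Y)\ge R(X)+\frac s2S(X)\big(\rho(X)^2-|Y-c(X)|^2\big)
\]
for $Y\in\Omega$, and \eqref{ball} follows. For $Y\in\Gamma$ it is trivial.
\end{proof}

\begin{definition}
Let $x\in\Gamma$, $|e|=1$, and $\lambda\in(0,\infty]$. We say that $(e,\lambda)$ touches $\Gamma$ at $x$ if
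\[
m(y):=\frac{|y-x|^2}{2\lambda}-(y-x)\cdot e\ge0\qquad\text{for }y\in\Gamma .
\]
\end{definition}

For $\lambda<\infty$ this means that $B(x+\lambda e,\lambda)\subset\Omega$. In all cases $\delta(x+te)=t$ for $0<t\le\lambda$. For a function $f$ on $\Gamma$ and $t>0$, we set
\[
\cP_tf:=t^{\beta+2}\int\frac{f(y)\,d\sigma(y)}{(t^2+|y-x|^2)^{(s+2)/2}},
\qquad\text{and}\qquad M(t):=\cP_tm.
\]
By \eqref{AR}, $\cP_t(|y-x|^i)\lesssim t^i$ for $i=0,1,2$. Therefore
\begin{equation}\label{Mtriv}
M(t)\lesssim t+\frac{t^2}\lambda,\qquad \cP_t\big(|(y-x)\cdot e|\big)\le M(t)+C\frac{t^2}\lambda .
\end{equation}

\begin{lemma}\label{Lmono}
Let $\sigma\in\cG$, and assume that $(e,\lambda)$ touches $\Gamma$ at $x$. Then
\begin{equation}\label{mono}
\frac d{dt}\ln\frac t{D(x+te)}\ge\frac{M(t)}{Ct^2}-\frac C\lambda\qquad\text{for }0<t<\lambda .
\end{equation}
Moreover, every tangent measure at $x$ is supported in $e^\perp$.
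\end{lemma}

\begin{proof}
Take $x=0$ and $X=te$. By \eqref{grad}, the left-hand side of \eqref{mono} equals
\[
\frac1t-\frac{t-c\cdot e}{\rho^2}=\frac{|c|^2-t\,c\cdot e}{t\rho^2}\ \ge\ -\frac{c\cdot e}{\rho^2}
=\frac1{\rho^2S}\int\Big(m(y)-\frac{|y|^2}{2\lambda}\Big)\frac{d\sigma(y)}{|X-y|^{s+2}} .
\]
For $y\in\Gamma$ we have $|X-y|\ge t$, hence $|X-y|^2\eqsim t^2+|y|^2$. Since $m\ge0$, $\rho\eqsim t$, and $S\eqsim t^{-\beta-2}$, we get \eqref{mono}.

The quotient $t/D(te)$ is bounded from above and below, so $M(t)/t^2$ is integrable near $0$. As $M(t')\eqsim M(t)$ for $t'\in[t/2,t]$, we deduce that $M(t)=o(t)$. By \eqref{Mtriv},
\[
\int|y\cdot e|\jb y^{-s-2}d\sigma_{0,t}(y)=t^{-1}\cP_t(|y\cdot e|)\longrightarrow0\qquad\text{as }t\to0,
\]
which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{StepA}]
Assume that $\Gamma\subset H:=\{X_n=0\}$, and let $P\subset H$ be the affine hull of $\Gamma$. Note that $c$ takes its values in $P$. We equip $\R^n_+=\{X_n>0\}\subset\Omega$ with the hyperbolic metric $|dX|/X_n$, and we set
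\[
g(X):=\ln\frac{D(X)^2}{X_n},\qquad g_z(X):=\ln\frac{|X-z|^2}{X_n}\quad\text{for }z\in H .
\]
The function $g_z$ is a Busemann function. It satisfies $X_n|\nabla g_z|=1$, and its gradient lines are the geodesics issued from $z$. By \eqref{grad}, $\nabla g(X)=\nabla g_z(X)$ when $z=c(X)$. So the hyperbolic gradient of $g$ has length one everywhere, and consequently its integral curves are complete geodesics.

Fix $X\in\R^n_+$ and let $z:=c(X)$. The gradient lines of $g$ and $g_z$ through $X$ are geodesics with the same velocity at $X$, so they coincide. Both functions grow at unit speed along this geodesic, whence
\begin{equation}\label{geod}
Y\mapsto \frac{D(Y)}{|Y-z|}\ \text{ is constant on the geodesic issued from $z$ through $X$.}
\end{equation}
Letting $Y\to z$, we get $D(z)=0$. We have proved that $c(\R^n_+)\subset\Gamma$.

We claim that $c(\R^n_+)$ has nonempty interior in $P$. For a small vector $v$ parallel to $P$, let $X_v\in\R^n_+$ be the point that has the same projection on $H$ as $X+v$ and satisfies $|X_v-z|=|X-z|$. Then
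\[
|X_v-y|^2=|X-y|^2-2v\cdot(y-z)\qquad\text{for }y\in H.
\]
So the differential of $v\mapsto c(X_v)$ at $0$ is
\[
v\longmapsto\frac{s+2}{S(X)}\int(y-z)\,\big(v\cdot(y-z)\big)\,|X-y|^{-s-4}d\sigma(y).
\]
It is positive definite because $\Gamma$ spans $P$, and the claim follows from the inverse function theorem. Since $\Gamma\subset P$ has Hausdorff dimension $d$, we obtain that $\dim P=d$.

Suppose that there is a point in $P\setminus\Gamma$, and let $x$ be a closest point of $\Gamma$. Then some pair $(e,\lambda)$, with $e$ parallel to $P$, touches $\Gamma$ at $x$. By Lemma \ref{Lmono}, the tangent measures at $x$ are supported in a plane of dimension $d-1$, which contradicts \eqref{AR}. Hence $\Gamma=P$.

Finally take $X=x+te_n$ with $x\in P$ and $t>0$. If $z=c(X)$ were different from $x$, the geodesic in \eqref{geod} would be a half circle whose second endpoint lies in $P=\Gamma$, and \eqref{geod} would make $D$ positive at that point. So $c(X)=x$, and \eqref{grad} shows that $D(x+te_n)/t$ is constant. This means that
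\[
\int_P t^\beta(t^2+|x-y|^2)^{-s/2}d\sigma(y)
\]
does not depend on $x\in P$ or $t>0$. Up to a constant factor, the kernel is an approximation of the identity on $P$. Letting $t\to0$, we conclude that $\sigma$ is flat.
\end{proof}

Touching points always exist, since any closest point of $\Gamma$ to a point of $\Omega$ is one. Lemmas \ref{Lmono} and \ref{StepA} imply that
\begin{equation}\label{tanflat}
\text{for $\sigma\in\cG$, all the tangent measures at a touching point are flat.}
\end{equation}
In particular $\cG$ is empty unless $d$ is an integer, which we assume until the end of Section \ref{SD}.

\section{Proof of Lemma \ref{StepB}}\label{SB}

We first show that, to first order, the height of $\Gamma$ above a nearby plane is a harmonic function. Comparing $D$ with its mirror image eliminates the fluctuations of the density of $\sigma$, on which we have no quantitative control.

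\begin{lemma}\label{Llin}
Let $\sigma_j\in\cG$, with $0\in\Gamma_j$, converge to a flat measure $\mu$ with support $P$. Let $e_j$ be unit vectors that converge to $e\perp P$, and let $\epsilon_j>0$ satisfy
\[
\sup_j\ \epsilon_j^{-1}\int|y\cdot e_j|\jb y^{-s-2}d\sigma_j(y)<\infty .
\]
Then there are a subsequence and a harmonic function $h$ on $P$, with $\jb y^{-s-2}h\in L^1(\mu)$, such that
\begin{equation}\label{lin}
\epsilon_j^{-1}\int\varphi(y)\,(y\cdot e_j)\,d\sigma_j(y)\longrightarrow\int\varphi h\,d\mu
\end{equation}
for every continuous $\varphi$ such that $\jb y^{s+2}\varphi(y)$ has a finite limit at infinity.
\end{lemma}

\begin{proof}
Along a subsequence, the signed measures $\epsilon_j^{-1}(y\cdot e_j)\jb y^{-s-2}\sigma_j$ converge weakly on the compact space $\R^n\cup\{\infty\}$. The limit consists of a mass $a\in\R$ at infinity and of a finite measure $\jb y^{-s-2}\psi$ on $P$. We have to prove that $a=0$ and that $\psi=h\mu$ with $h$ harmonic. For $x\in P$ and $t>0$, set
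\[
F(x,t):=t^{\beta+2}\Big(a+\int_P\big(t^2+|x-y|^2\big)^{-(s+2)/2}d\psi(y)\Big).
\]
Differentiating the kernel, we find that
\begin{equation}\label{F1}
\Delta_xF+\partial_t^2F-\frac{\beta+1}t\,\partial_tF=0 .
\end{equation}

Let $X=x+\xi$, with $x\in P$ and $\xi\in P^\perp$, stay in a compact subset of $\R^n\setminus P$, and let $X^j:=X-2(X\cdot e_j)e_j$. We have
\[
|X^j-y|^2=|X-y|^2+4(X\cdot e_j)(y\cdot e_j).
\]
For $j$ large, $|X-y|$ is comparable to $\jb y$ on $\Gamma_j$, and $\sup_{\Gamma_j}|y\cdot e_j|\jb y^{-2}\to0$. Therefore
\[
R_j(X)-R_j(X^j)=2s\,(X\cdot e_j)\int(y\cdot e_j)\,|X-y|^{-s-2}\,(1+o(1))\,d\sigma_j(y),
\]
where $o(1)$ is uniform in $X$ and $y$. It follows that
\[
\epsilon_j^{-1}\big(R_j(X)-R_j(X^j)\big)\longrightarrow 2s\,(\xi\cdot e)\,|\xi|^{-\beta-2}F(x,|\xi|)
\]
locally uniformly in $\R^n\setminus P$. The derivative of $\Phi(D)$ with respect to $R=D^{-\beta}$ is $-\beta^{-1}D^{\beta+2-k}$, and both $D_j(X)$ and $D_j(X^j)$ tend to the same constant multiple of $|\xi|$. So the harmonic functions $\epsilon_j^{-1}\big[\Phi(D_j(X))-\Phi(D_j(X^j))\big]$ converge locally uniformly to a nonzero multiple of $(\xi\cdot e)|\xi|^{-k}F(x,|\xi|)$. This function is thus harmonic in $\R^n\setminus P$, which is equivalent to
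\begin{equation}\label{F2}
\Delta_xF+\partial_t^2F-\frac{k-1}t\,\partial_tF=0 .
\end{equation}

Since $\beta+1\ne k-1$, the equations \eqref{F1} and \eqref{F2} give $\partial_tF=0$ and $\Delta_xF=0$. As $t\to0$, $F(\cdot,t)$ tends to a positive multiple of $\psi$ in the sense of distributions on $P$. So $\psi=h\mu$ with $h$ harmonic. By the mean value property, $F(x,t)-at^{\beta+2}$ does not depend on $t$, and hence $a=0$.
\end{proof}

\begin{definition}\label{Dflat}
Let $x\in\Gamma$ and $r,\epsilon>0$. We say that $\Gamma$ is $\epsilon$-flat at $(x,r)$ if there is a $d$-plane $P$ through $x$ such that $|\delta-\dist(\cdot,P)|\le\epsilon r$ on $B(x,r/\epsilon)$.
\end{definition}

The next lemma turns the one-sided quadratic bound at a touching point into a two-sided one.

\begin{lemma}\label{Lquad}
There is $\epsilon_0>0$ with the following property. Let $\sigma\in\cG$, and assume that $(e,\lambda)$ touches $\Gamma$ at $x$, with $\lambda<\infty$. If $\Gamma$ is $\epsilon_0$-flat at $(x,t)$ for all $t\in(0,r]$, then
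\begin{equation}\label{quad}
\cP_t\big(|(y-x)\cdot e|\big)\lesssim t^2/\lambda\qquad\text{for }0<t\le r .
\end{equation}
\end{lemma}

\begin{proof}
We claim that there is $A\ge1$ such that, if $\Gamma$ is $A^{-1}$-flat at $(x,t)$, then
\begin{equation}\label{step}
M(t)>At^2/\lambda\quad\Longrightarrow\quad M(t/2)\ge\tfrac34M(t).
\end{equation}
If not, after rescaling and rotating, we find $\sigma_j\in\cG$ such that $\Gamma_j$ is $j^{-1}$-flat at $(0,1)$, is touched at $0$ by $(e,\lambda_j)$, and satisfies
\[
\epsilon_j:=M_j(1)>j/\lambda_j,\qquad M_j(1/2)<\tfrac34\epsilon_j .
\]
By \eqref{Mtriv}, $\lambda_j\to\infty$. A subsequence of $\sigma_j$ converges to a measure $\mu\in\cG$ whose support is a $d$-plane $P\ni0$, and $\mu$ is flat by Lemma \ref{StepA}. As $y\cdot e\le0$ on $P$, we have $e\perp P$. By \eqref{Mtriv} again, Lemma \ref{Llin} applies. The term $|y|^2/(2\lambda_j)$ contributes $o(\epsilon_j)$ to $M_j(t)$. So for each fixed $t>0$,
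\[
\frac{M_j(t)}{\epsilon_j}\longrightarrow-t^{\beta+2}\int\frac{h(y)\,d\mu(y)}{(t^2+|y|^2)^{(s+2)/2}} .
\]
By the mean value property, the limit does not depend on $t$. It equals $1$ for $t=1$, so $M_j(1/2)/\epsilon_j\to1$. This contradiction proves the claim.

Take $\epsilon_0:=A^{-1}$. If $M(t)>At^2/\lambda$ for some $t\le r$, we can iterate \eqref{step} and get $M(2^{-i}t)\ge(3/4)^iM(t)$ for all $i$. This is incompatible with \eqref{Mtriv}. Hence $M(t)\le At^2/\lambda$, and \eqref{quad} follows from \eqref{Mtriv}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{StepB}]
A continuous function is superharmonic if every $C^2$ function that touches it from below has a nonpositive Laplacian at the contact point. Since $\Phi'>0$, we may write the test function as $\Phi(f)$, where $f\le\delta$ near a point $X_0\in\Omega$ and $f(X_0)=\delta(X_0)=:\lambda$. Assume that $0$ is a closest point of $\Gamma$ to $X_0$, write $X_0=\lambda e$, and let $Q$ be the Hessian of $f$ at $X_0$. As $f(X)\le|X|$ near $X_0$, with equality at $X_0$,
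\begin{equation}\label{Qnormal}
\nabla f(X_0)=e,\qquad Q\le\lambda^{-1}(I-e\otimes e).
\end{equation}
Thus $\Delta[\Phi(f)](X_0)=\lambda^{1-k}\big(\operatorname{tr}Q-(k-1)/\lambda\big)$, and we need to show that $\operatorname{tr}Q\le(k-1)/\lambda$.

For small $y\in\Gamma$, we have $f(X_0+y)\le\delta(X_0+y)\le|X_0|=f(X_0)$. Therefore
\begin{equation}\label{taylor}
y\cdot e\le-\tfrac12\,Qy\cdot y+o(|y|^2)\qquad\text{as }y\to0\text{ in }\Gamma .
\end{equation}
The pair $(e,\lambda)$ touches $\Gamma$ at $0$. By \eqref{tanflat}, $\Gamma$ is $\epsilon_0$-flat at $(0,t)$ for all small $t$. So Lemma \ref{Lquad} gives
\[
\int|y\cdot e|\jb y^{-s-2}d\sigma_{0,t}(y)\lesssim t/\lambda\qquad\text{for small }t.
\]
Choose $t_j\to0$ such that $\sigma_{0,t_j}$ converges. The limit is flat, and its support $P$ is orthogonal to $e$. We apply Lemma \ref{Llin} with $e_j=e$ and $\epsilon_j=t_j$. By \eqref{taylor} and \eqref{lin}, the resulting harmonic function satisfies $h(y)\le-\frac12Qy\cdot y$ on $P$. Averaging over the sphere of radius $r$ in $P$, we get
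\[
h(0)\le-\frac{r^2}{2d}\operatorname{tr}(Q|_P)\qquad\text{for all }r>0 .
\]
So $\operatorname{tr}(Q|_P)\le0$. Since $e\in P^\perp$, \eqref{Qnormal} gives $\operatorname{tr}(Q|_{P^\perp})\le(k-1)/\lambda$. We add the two inequalities to conclude.
\end{proof}

\section{Proof of Lemma \ref{StepC}}\label{SC}

Let $\cG_1$ be the class of measures in $\cG$ for which $D\le\delta$. It is stable under rescalings and weak limits.

\begin{lemma}\label{Lext}
Let $\sigma\in\cG_1$.
\begin{enumerate}[(a)]
\item If $D(X_0)=\delta(X_0)$ for some $X_0\in\Omega$, then $\sigma$ is flat and $D\equiv\delta$.
\item Given $\epsilon>0$ and $K\ge1$, there is $\eta(\epsilon,K)>0$, independent of $\sigma$, such that $\Gamma$ is $\epsilon$-flat at $(x,r)\in\Gamma\times(0,\infty)$ whenever some point $X$ satisfies
\[
|X-x|\le Kr\qquad\text{and}\qquad r/K\le\delta(X)\le(1+\eta(\epsilon,K))D(X).
\]
\end{enumerate}
\end{lemma}

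\begin{proof}
By Lemma \ref{StepB}, the function $\Phi(\delta)-\Phi(D)\ge0$ is superharmonic. In case (a) it vanishes at $X_0$, so $D=\delta$ on the component of $\Omega$ that contains $X_0$. Assume that $0$ is a closest point of $\Gamma$ to $X_0$, set $e:=X_0/|X_0|$, and let $\lambda$ be the supremum of the numbers $t$ such that $\delta(te)=t$. If $\lambda$ were finite, $t\mapsto\delta(te)=D(te)$ would be analytic near $\lambda$, and thus equal to $t$ slightly beyond $\lambda$. So $\lambda=\infty$. Then $(e,\infty)$ touches $\Gamma$ at $0$, and $D(te)=t$ for all $t>0$. By \eqref{mono}, $M\equiv0$, that is, $\Gamma\subset e^\perp$. By Lemma \ref{StepA}, $\sigma$ is flat. Then $D/\delta$ is constant, and (a) follows.

If (b) failed, we could rescale a sequence of counterexamples so that $(x,r)=(0,1)$. A limit of this sequence satisfies the assumption of (a), so it is flat, a contradiction.
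\end{proof}

By Lemma \ref{Lbary}, there is a constant $K_0\ge2$ such that
\[
|\nabla D|^{-1}=\rho/D\le K_0\qquad\text{in }\Omega.
\]
We call \emph{ascending flow} the flow of $\nabla D/|\nabla D|^2$. It is defined in $\Omega$ for all positive times, its speed is at most $K_0$, and $D$ grows along it at unit rate. In particular, the function
\[
q(Y,t):=\dist\big(Y,\{D\ge t\}\big)
\]
is Lipschitz on $\R^n\times(0,\infty)$. The next construction borrows from the critical point theory of distance functions \cite{GS}. It relies on the inscribed ball property \eqref{ball}, which is similar to noncollapsing for curvature flows \cite{An}.

\begin{lemma}\label{Lflow}
Let $\sigma\in\cG$, $t_0>0$, and $0<\tau\le t_0/4$. There are maps $\phi_t:\R^n\to\R^n$, $t\ge t_0$, jointly continuous in $(Y,t)$, such that $|\phi_t(Y)-Y|\le K_0(t-t_0)$ and such that, for each $Y$,
\[
t\longmapsto\max\Big\{\frac12,\ \frac{q(\phi_t(Y),t)+\tau}t\Big\}\quad\text{is nonincreasing on }[t_0,\infty).
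\]
\end{lemma}

\begin{proof}
Set $\nu:=\nabla D/|\nabla D|$, so that $\nu(X)=(X-c(X))/\rho(X)$ by \eqref{grad}. When $q=q(Y,t)>0$, let $\cN(Y,t)$ be the set of points of $\{D\ge t\}$ that are closest to $Y$. Each $X\in\cN(Y,t)$ satisfies $D(X)=t$ and $X-Y=q\,\nu(X)$. We claim that there is a vector $V$, with $|V|\le K_0$, such that
\begin{equation}\label{V}
\frac{\rho(X)}t-V\cdot\nu(X)<\frac{q(Y,t)+\tau}t\qquad\text{for all }X\in\cN(Y,t).
\end{equation}
If $\rho\le q$ on $\cN(Y,t)$, we take $V=0$. Otherwise $\rho(X)>q$ for some $X\in\cN(Y,t)$. The balls $B(Y,q)$ and $B(c(X),\rho(X))$ are internally tangent at $X$, so the second one contains $\overline{B(Y,q)}\setminus\{X\}$. By \eqref{ball}, $\cN(Y,t)=\{X\}$, and we take $V=K_0\nu(X)$.

The set $\cN(Y,t)$ is compact and depends upper semicontinuously on $(Y,t)$. So a vector that satisfies \eqref{V} at one point also satisfies it nearby. The condition is convex in $V$. With a partition of unity and a cut-off function, we obtain a smooth vector field $V(Y,t)$ on $\R^n\times(0,\infty)$, bounded by $K_0$, that satisfies \eqref{V} whenever $q(Y,t)\ge t/4$. Let $\phi_t$ be its flow, with $\phi_{t_0}$ the identity.

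Let $Y(t)$ be a trajectory, and consider a time $t\ge t_0$ at which $(q(Y(t),t)+\tau)/t\ge1/2$. Then $q(Y(t),t)\ge t/4$. Pick $X\in\cN(Y(t),t)$, and move it by the ascending flow to points $X(t')$ with $D(X(t'))=t'$, $t'\geq t$. Its initial velocity is $\rho(X)\nu(X)/t$. We have $q(Y(t'),t')\le|X(t')-Y(t')|$, with equality at $t'=t$. So the upper right derivative of $q(Y(\cdot),\cdot)$ at $t$ is at most the left-hand side of \eqref{V}. Hence the continuous function $(q(Y(t),t)+\tau)/t$ has a negative upper right derivative whenever it is at least $1/2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{StepC}]
Fix $\kappa\in(0,1)$ such that $D\ge2\kappa\delta$, and set $K:=K_0+2$. Fix $\epsilon>0$, small in terms of $n$, $K_0$, and $\kappa$. Let $\eta\in(0,1/4)$ be any number such that $2\eta\le\eta(\epsilon,K)$.

\smallskip
\emph{A transverse disc.} Take points $X_j$ with $D(X_j)/\delta(X_j)\to1$. Let $x_j\in\Gamma$ be closest to $X_j$, and let $t_j:=\delta(X_j)$. By Lemma \ref{Lext}(a), a subsequence of $\sigma_{x_j,t_j}$ converges to a flat measure whose smooth distance is the distance to its support $P$. We fix a large $j$ in this subsequence and set
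\[
x:=x_j,\qquad t_0:=t_j,\qquad N:=\{x+\xi:\ \xi\in P^\perp,\ |\xi|\le2t_0\}.
\]
Then $\Gamma$ is $\epsilon$-flat at $(x,t_0)$, with the plane $P_{t_0}:=x+P$. In addition, $D(x+\xi)\ge t_0$ for $\xi\in P^\perp$ with $(1+\eta)t_0\le|\xi|\le2t_0$. So $q(\cdot,t_0)\le(1+\eta)t_0$ on $N$, and $q(\cdot,t_0)=0$ on the $(k-1)$-sphere $\partial N$.

We apply Lemma \ref{Lflow} with $\tau=\eta t_0$. For all $t\ge t_0$, we get
\begin{equation}\label{disc}
\phi_t(N)\subset\overline{B(x,K_0t)},\qquad q(\cdot,t)\le(1+2\eta)t\ \text{ on }\phi_t(N),
\end{equation}
and $q(\cdot,t)\le t/2$ on $\phi_t(\partial N)$. Since $\delta\ge t$ on $\{D\geq t\}$, the last bound gives
\begin{equation}\label{sphere}
\delta\ge t/2\qquad\text{on }\phi_t(\partial N).
\end{equation}

\smallskip
\emph{The disc keeps meeting $\Gamma$.} Let $T\ge t_0$, and assume that $\Gamma$ is $\epsilon$-flat at $(x,t)$, with a plane $P_t$, for each $t\in[t_0,T]$. We claim that $\phi_T(N)\cap\Gamma\ne\emptyset$.

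By \eqref{disc} and \eqref{sphere}, $\phi_t(\partial N)$ is at distance at least $t/3$ from $P_t$. Say that $t\in[t_0,T]$ is \emph{linked} if $\phi_t|_{\partial N}$ has no continuous extension from $N$ to $\R^n\setminus P_t$. The time $t_0$ is linked, because $N$ does not retract onto $\partial N$. If $t'$ is close to $t$, the planes $P_t$ and $P_{t'}$ both contain $x$ and make an angle $\lesssim\epsilon$. So a rotation $O$ about $x$ maps $P_t$ to $P_{t'}$ and satisfies $|OY-Y|\lesssim\epsilon|Y-x|$. As $\epsilon$ is small, $|O\phi_t-\phi_{t'}|<t'/3$ on $\partial N$ when $t'$ is close enough to $t$, and these two maps are then homotopic in $\R^n\setminus P_{t'}$. Thus being linked is a locally constant property, and $T$ is linked.

Suppose that $\phi_T(N)\subset\Omega$. Let $\Pi:\Omega\to\{D\ge\kappa T\}$ be the continuous map that moves $Y$ by the ascending flow during the time $(\kappa T-D(Y))_+$. By \eqref{sphere}, $\Pi\circ\phi_T=\phi_T$ on $\partial N$. The set $\Pi(\phi_T(N))$ lies in $\overline{B(x,2K_0T)}\cap\{\delta\ge\kappa T\}$, which does not meet $P_T$ since $\epsilon$ is small. So $T$ is not linked. This contradiction proves the claim.

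\smallskip
\emph{Induction on scales.} For $T$ as above, take $y\in\phi_T(N)\cap\Gamma$, and let $X_T$ be a point of $\{D\ge T\}$ that is closest to $y$. By \eqref{disc},
\begin{equation}\label{XT}
|X_T-x|\le KT,\qquad T\le D(X_T)\le\delta(X_T)\le(1+2\eta)T .
\end{equation}
By Lemma \ref{Lext}(b), $\Gamma$ is $\epsilon$-flat at $(x,t)$ for all $t\in[T,2T]$. Starting from $T=t_0$, we obtain by induction that $\Gamma$ is $\epsilon$-flat at $(x,t)$ for all $t\ge t_0$. So there is a point that satisfies \eqref{XT} for every $T\ge t_0$.

Now let $\sigma_\infty\in\cG_1$ be a blow-down of $\sigma$. Passing to the limit in \eqref{XT}, we find a point $X$ such that $|X|\le K$ and $1\le D_\infty(X)\le\delta_\infty(X)\le1+2\eta$. This holds for all small $\eta$, and $K$ does not depend on $\eta$. Hence $D_\infty=\delta_\infty=1$ at some point, and Lemma \ref{Lext}(a) ends the proof.
\end{proof}

\section{Proof of Lemma \ref{StepD}}\label{SD}

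Assume that $0\in\Gamma$, and define
\[
E(r):=\min_{|e|=1}\ \sup_{y\in r^{-1}\Gamma}\ |y\cdot e|\,\jb y^{-3/2}.
\]
By Lemma \ref{StepC}, $E(r)\to0$ as $r\to\infty$. Suppose that $\Gamma$ lies in no hyperplane, so that $E(r)>0$ for all $r$. We shall prove that
\begin{equation}\label{improve}
E(r/400)\le\tfrac12E(r)\qquad\text{for all large }r.
\end{equation}
This is enough. Indeed, for $r$ large it yields $E(r)\le2^{-i}E(400^ir)$ for all $i$, so that $E(r)=0$, a contradiction.

Assume that \eqref{improve} fails along a sequence $r_j\to\infty$. Set $\sigma_j:=\sigma_{0,r_j}\in\cG_1$ and $\epsilon_j:=E(r_j)$, and let $e_j$ attain the minimum in $E(r_j)$. Along a subsequence, $e_j\to e$, and $\sigma_j$ converges to a flat measure $\mu$ whose smooth distance is the distance to its support $P$. Since $\epsilon_j\to0$, we have $e\perp P$. Lemma \ref{Llin} applies and gives a harmonic function $h$ on $P$, with $|h|\le\jb y^{3/2}$. By Liouville's theorem, $h(y)=h_0+v\cdot y$, where $v\in P$ and $|v|\le2$. The linear functions
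\[
u_j(y):=\epsilon_j^{-1}\,y\cdot(e_j-\epsilon_jv)
\]
satisfy
\begin{equation}\label{uj}
|u_j|\le3\jb y^{3/2}\ \text{ on }\Gamma_j,\qquad u_j\,\sigma_j\rightharpoonup h_0\,\mu .
\end{equation}
We need to upgrade this weak convergence to a uniform one.

Fix $a>0$, and let $y_j$ maximize $u_j(y)-a|y|^2$ on $\Gamma_j$. The maximum is nonnegative because $0\in\Gamma_j$, so the points $y_j$ are bounded by \eqref{uj}. We claim that
\begin{equation}\label{maxu}
0\le\limsup_{j\to\infty}\ \max_{\Gamma_j}\big(u_j-a|y|^2\big)\le h_0 .
\end{equation}
To prove it, we pass to a subsequence that realizes the upper limit, and along which $y_j\to z\in P$ and $u_j(y_j)\to\ell$. It suffices to show that $\ell=h_0$.

Set $w_j:=e_j-\epsilon_jv-2a\epsilon_jy_j$, so that $w_j\to e$. The maximality of $y_j$ reads
\[
(y-y_j)\cdot w_j\le a\epsilon_j|y-y_j|^2\qquad\text{for }y\in\Gamma_j .
\]
So $(\tilde e_j,\lambda_j)$ touches $\Gamma_j$ at $y_j$, where $\tilde e_j:=w_j/|w_j|$ and $\lambda_j:=|w_j|/(2a\epsilon_j)\to\infty$. Moreover $D_j(y_j+\tilde e_j)\to\dist(z+e,P)=1$. Integrating \eqref{mono} between $t$ and $1$, we obtain
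\[
\sup_{0<t\le1}\ \ln\frac{\delta_j(y_j+t\tilde e_j)}{D_j(y_j+t\tilde e_j)}\le\ln\frac1{D_j(y_j+\tilde e_j)}+\frac C{\lambda_j}\longrightarrow0 .
\]
By Lemma \ref{Lext}(b), for $j$ large, $\Gamma_j$ is $\epsilon_0$-flat at $(y_j,t)$ for \emph{every} $t\in(0,1]$. Lemma \ref{Lquad} then gives
\[
\int_{B(y_j,t)}\epsilon_j^{-1}\,|(y-y_j)\cdot w_j|\,d\sigma_j(y)\lesssim a\,t^{d+2}\qquad\text{for }0<t\le1 .
\]
The integrand equals $|u_j(y)-u_j(y_j)-2a\,y_j\cdot(y-y_j)|$. By \eqref{uj} and the lower semicontinuity of the total variation,
\[
\int_{B(z,t)}|h_0-\ell-2a\,z\cdot(y-z)|\,d\mu(y)\lesssim a\,t^{d+2}.
\]
We divide by $t^d$ and let $t\to0$ to get $\ell=h_0$. This proves \eqref{maxu}.

The same argument applies to $-u_j$ and $-h_0$. So $h_0=0$, and $\limsup_j\max_{\Gamma_j}(|u_j|-a|y|^2)=0$ for every $a>0$. In particular, $u_j\to0$ uniformly on $\Gamma_j\cap\overline{B(0,1)}$.

We now test $E(r_j/400)$ with the direction of $e_j-\epsilon_jv$, whose length tends to $1$:
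\[
\limsup_{j\to\infty}\frac{E(r_j/400)}{\epsilon_j}\le\limsup_{j\to\infty}\ \sup_{y\in\Gamma_j}\frac{400\,|u_j(y)|}{\jb{400y}^{3/2}} .
\]
The points with $|y|\le1$ contribute $o(1)$. By \eqref{uj}, the other ones contribute at most $3\cdot2^{3/4}/20<1/2$. This contradicts the choice of $r_j$. Hence \eqref{improve} holds, which proves Lemma \ref{StepD} and Theorem \ref{Main1}. \qed

\section{Proof of Theorems \ref{Main2} and \ref{Main3}}\label{SE}

In this section $d\in(0,n-1)$ is any real number, and $\sigma$ only satisfies \eqref{AR}. When $d$ is not an integer, we agree that $\Gamma$ is never $\epsilon$-flat. By \cite[Lemmas 2.1 and 11.6]{DFM1}, $\Omega$ is connected, and there is a constant $K$ such that the sets
\[
W(x,r):=\{X\in B(x,r):\ \delta(X)\ge r/K\},\qquad x\in\Gamma,\ r>0,
\]
have Lebesgue measure $\gtrsim r^n$. We measure the failure of \eqref{eq} near $X\in\Omega$ by
\[
\theta(X):=\delta(X)^{-d}\,\sup_\varphi\Big|\int D^{1-k}\,\nabla D\cdot\nabla\varphi\Big| ,
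\]
where $\varphi\in C_0^\infty(B_X)$ satisfies $|\nabla^i\varphi|\le\delta(X)^{-i}$ for $i=0,1,2$. This quantity is bounded and scale invariant.

\begin{lemma}\label{Lcomp}
For each $\epsilon>0$, there is $\eta>0$ such that $\Gamma$ is $\epsilon$-flat at $(x,r)$ whenever $\theta(X)\le\eta$ for some $X\in W(x,r)$.
\end{lemma}

\begin{proof}
Otherwise we rescale a sequence of counterexamples so that $(x,r)=(0,1)$, and we take a limit. It satisfies \eqref{eq} in some ball of its domain. By analyticity and connectedness, it satisfies \eqref{eq} in the whole domain. So it is flat by Theorem \ref{Main1}, a contradiction.
\end{proof}

\begin{lemma}\label{Ltheta}
If $u$ is a positive solution of $L_{\beta,\gamma}u=0$ in $B_X$, then
\begin{equation}\label{th1}
\theta(X)\lesssim\osc_{B_X}\ln\big(u/D^{1-\gamma}\big).
\end{equation}
If $b$ and $\mathcal V$ are as in Theorem \ref{Main2}(iv), then
\begin{equation}\label{th2}
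\theta(X)\lesssim\fint_{B_X}\big(|\mathcal V|+D|\nabla b|\big).
\end{equation}
The constants also depend on $\gamma$ in \eqref{th1}, and on the bounds for $b$, $1/b$, and $\mathcal V$ in \eqref{th2}.
\end{lemma}

\begin{proof}
For \eqref{th1}, we may assume that the oscillation $o$ is at most $1$, and that $u(X)=D(X)^{1-\gamma}$. Then $|u-D^{1-\gamma}|\lesssim o\,\delta(X)^{1-\gamma}$ on $B_X$. Since $u$ is a solution,
\[
(1-\gamma)\int D^{1-k}\nabla D\cdot\nabla\varphi=\int D^{1-k+\gamma}\,\nabla(D^{1-\gamma}-u)\cdot\nabla\varphi=\int(D^{1-\gamma}-u)\,L_{\beta,\gamma}\varphi .
\]
As $|L_{\beta,\gamma}\varphi|\lesssim\delta(X)^{\gamma-k-1}$, we get \eqref{th1}. For \eqref{th2}, we test the equation in (iv) with the Lipschitz function $\varphi/b$. This gives
\[
\int D^{1-k}\nabla D\cdot\nabla\varphi=\int D^{1-k}\Big(\frac{\varphi}{b^2}\,(b\nabla D+\mathcal V)\cdot\nabla b-\frac1b\,\mathcal V\cdot\nabla\varphi\Big),
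\]
and \eqref{th2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
As recalled in the introduction, (i) implies (iv) and (v) by \cite{Fen}, and it implies the Carleson measure estimate in (ii) by \cite{DFM3}. The function in (ii) is always bounded, by Harnack's inequality and interior gradient estimates.

If (v) holds, set $v:=D_{n-d-2}/D$. The vector field
\[
D_{n-d-2}^{1-k}\nabla D_{n-d-2}=\big(v^{2-k}\nabla D+v^{1-k}D\nabla v\big)D^{1-k}
\]
is divergence free, since it is a multiple of the gradient of the Newtonian potential of $\sigma$. So (iv) holds with $b=v^{2-k}$ and $\mathcal V=v^{1-k}D\nabla v$.

By Fubini's theorem and Chebyshev's inequality, for $f\in CM$ and $\eta>0$,
\begin{equation}\label{cheb}
\Big\{X\in\Omega:\ \fint_{B_X}|f|^2>\eta\Big\}\quad\text{is a Carleson set.}
\end{equation}
If $f$ is the bounded function in (ii), Morrey's inequality gives
\[
\osc_{B_X}\ln\big(G/D^{1-\gamma}\big)\lesssim\Big(\fint_{B_X}|f|^{2n}\Big)^{1/(2n)}\lesssim\Big(\fint_{B_X}|f|^2\Big)^{1/(2n)}.
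\]
So (ii) implies (iii).

It remains to deduce (i) from (iii) or (iv). In both cases, Lemma \ref{Ltheta} and \eqref{cheb} show that $Z_\eta:=\{\theta>\eta\}$ is a Carleson set for every $\eta>0$. Let $\epsilon>0$, and let $\mathcal B_\epsilon$ be the set of pairs $(x,r)$ at which $\Gamma$ is not $\epsilon$-flat. With $\eta$ as in Lemma \ref{Lcomp}, we have $W(x,r)\subset Z_\eta$ for $(x,r)\in\mathcal B_\epsilon$. Therefore, for $x_0\in\Gamma$ and $r_0>0$,
\[
\begin{split}
\int_0^{r_0}\!\!\int_{B(x_0,r_0)}\mathbf 1_{\mathcal B_\epsilon}(x,r)\,\frac{d\sigma(x)\,dr}r
&\lesssim\int_0^{r_0}\!\!\int_{B(x_0,r_0)}\frac{|Z_\eta\cap W(x,r)|}{r^n}\,\frac{d\sigma(x)\,dr}r\\
&\lesssim\int_{Z_\eta\cap B(x_0,2r_0)}\delta^{d-n}\,dX\le C_\epsilon\,r_0^d .
\end{split}
\]
If $d$ were not an integer, the left-hand side would be infinite. So $d$ is an integer. The estimate, valid for all $\epsilon>0$, is the bilateral weak geometric lemma for $\Gamma$, which implies uniform rectifiability by \cite[Theorem I.2.4]{DS}.
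\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
Let $x\in\Gamma'$, let $\sigma_\infty=\lim\sigma_{x,r_j}$ be a tangent measure, and let $X$ lie outside of its support. For $j$ large, the balls $B_{x+r_jX}$ lie in a fixed cone with vertex $x$. By \eqref{th1}, $\theta(x+r_jX)\to0$. Hence $\sigma_\infty$ satisfies \eqref{eq} near $X$. As $X$ is arbitrary, Theorem \ref{Main1} shows that $d$ is an integer and that $\sigma_\infty$ is flat.

At $\sigma$-almost every point of $\Gamma'$, the measures $\sigma$ and $\sigma|_{\Gamma'}$ have the same densities and the same tangent measures. We conclude with the Marstrand--Mattila criterion \cite[Chapter 16]{Ma}: a Radon measure is $d$-rectifiable if, at almost every point, its lower and upper $d$-densities are positive and finite and all its tangent measures are flat.
\end{proof}

\end{document}
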